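\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\not\leftrightarrow}
\newcommand{\es}{\varnothing}
\newcommand{\sm}{\setminus}
\newcommand{\one}{\mathbf{1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Sharp infrared bound]{Sharp infrared bound and exact infrared asymptotics in the quantum Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

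\begin{abstract}
We prove an infrared bound for the transverse field Ising model which has optimal constants and contains a mass term. In dimension at least 4 (ground state), respectively 5 (positive temperature), we then find the exact infrared behaviour: the inverse of the Fourier transformed Schwinger function is asymptotic to $A(\lc-\lambda)+a|k|^2+bl^2$, at whatever relative speeds $\lambda\uparrow\lc$, $k\to0$ and $l\to0$. We also obtain exact asymptotics for the susceptibility and the correlation lengths. The main tool is a random dilution of the lattice which acts on the two-point function like the addition of a mass.
\end{abstract}

\maketitle

\section{Introduction}

An infrared bound compares the two-point function of a spin system with that of a free field. Such bounds were introduced to prove the existence of phase transitions~\cite{FSS,DLS}, and they are the input for the classical proofs of mean-field behaviour~\cite{Aiz,AG}. For the transverse field Ising model, a bound which depends on frequency as well as momentum is due to Bj\"ornberg~\cite{Bj}. In this article we find the optimal form of that bound. We then show that, above the upper critical dimension, the two-point function is asymptotically equal to that of a massive free field.

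Let $\Lambda=(\ZZ/2N)^d$ with $N\geq2$, let $\lambda,\delta>0$, and consider the Hamiltonian
\[
H=-\lambda\sum_{x\sim y}\sigma^{(3)}_x\sigma^{(3)}_y-\delta\sum_{x}\sigma^{(1)}_x
\]
on $\bigotimes_{x\in\Lambda}\mathbb C^2$. The $\sigma^{(i)}$ are Pauli matrices and the first sum is over unordered pairs of neighbours. Write $\langle\cdot\rangle_{\Lambda,\beta}$ for the Gibbs state at inverse temperature $\beta$. The \emph{Schwinger function} is the $\beta$-periodic function given for $0\le t\le\beta$ by
\[
c_\Lambda(x,t)=\tr\big(e^{-(\beta-t)H}\sigma^{(3)}_xe^{-tH}\sigma^{(3)}_0\big)\big/\tr\, e^{-\beta H}.
\]
For $k\in\frac{\pi}{N}\Lambda$ and $l\in\frac{2\pi}{\beta}\ZZ$ let
\[
\hat c_\Lambda(k,l)=\sum_{x\in\Lambda}\int_{-\beta/2}^{\beta/2}c_\Lambda(x,t)e^{ik\cdot x+ilt}\,dt,
\qquad \hat L(k)=\sum_{j=1}^d(1-\cos k_j).
\]
The \emph{susceptibility} is $\chi_\Lambda=\hat c_\Lambda(0,0)$. The main theorem of~\cite{Bj} is
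\begin{equation}\label{old}
\hat c_\Lambda(k,l)\le\frac{48}{2\lambda\hat L(k)+l^2/2\delta}.
\end{equation}

We write $z=(x,t)$ and $p=(k,l)$, with $z_{d+1}=t$ and $p_{d+1}=l$, and $\int dz$ for summation over $x$ and integration over $t$. Infinite volume means $N\to\infty$, with $\beta=2N$ in the case of the ground state $\beta=\infty$. We use the following facts, see \cite[Section~6]{BG} and \cite[Section~3.3]{Bj}. For $d\ge2$ and $0<\beta\le\infty$ there is a critical value $\lc=\lc(\delta)\in(0,\infty)$. For $\lambda<\lc$ the infinite-volume state is unique, its Schwinger function $c=c_\lambda$ decays exponentially, $c_\Lambda\to c$ pointwise, and $\chi_\Lambda\to\chi=\int c\,dz$. Hence $c_\Lambda\to c$ in $L^1$ and $L^2$. Finally, $\chi\uparrow\infty$ as $\lambda\uparrow\lc$. The \emph{effective dimension} is
\[
D=d\quad\text{if }\beta<\infty,\qquad D=d+1\quad\text{if }\beta=\infty .
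\]

\subsection{Graphical representation}

Let $\eps=\beta/M$ and $\Gamma=\Lambda\times(\eps\ZZ/\beta\ZZ)$. Consider the classical nearest-neighbour Ising model on $\Gamma$ with coupling $J_e=\eps\lambda$ on spatial edges, and with $\tanh J_e=e^{-2\eps\delta}$ on temporal edges. Let $G(z,z')$ be its two-point function. By the Lie--Trotter formula, $G(0,\cdot)\to c_\Lambda$ uniformly as $\eps\to0$, together with its derivatives in the parameters. On $\Gamma$ we let $\int dz$ mean $\eps\sum_z$. Most of our inequalities are proved on $\Gamma$ and transferred by letting first $\eps\to0$ and then $N\to\infty$. Note that
\begin{equation}\label{small}
\tanh J_e/\cosh^2J_e\le\eps\max\{\lambda,4\delta\}\qquad\text{for every edge }e.
\end{equation}

\subsection{Main results}

The first result holds in all dimensions.

\begin{theorem}[Infrared bound]\label{irb}
Let $k\in\frac\pi N\Lambda$ and $l\in\frac{2\pi}\beta\ZZ$. Then
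\[
\hat c_\Lambda(k,l)\le\frac{1}{\chi_\Lambda^{-1}+2\lambda\hat L(k)+l^2/\big(4\delta\langle\sigma_0^{(1)}\rangle_{\Lambda,\beta}\big)} .
\]
Moreover $\hat c_\Lambda$ is non-increasing in $|l|$ and in each $|k_j|\in[0,\pi]$.
\end{theorem}

Since $0<\langle\sigma_0^{(1)}\rangle_{\Lambda,\beta}\le1$, this improves~\eqref{old}, and it passes to infinite volume when $\lambda<\lc$. None of the three coefficients can be increased. There is equality at $(k,l)=(0,0)$. The slope of $c_\Lambda(0,t)$ at $t=0+$ is $-2\delta\langle\sigma_0^{(1)}\rangle_{\Lambda,\beta}$, so the two sides are asymptotic as $l\to\infty$. And first-order perturbation theory gives $\hat c_\Lambda(k,0)^{-1}-\chi_\Lambda^{-1}=2\lambda\hat L(k)+O(\lambda^2)$ as $\lambda\to0$.

Our main result says that for $D>4$ the bound becomes an asymptotic equality at the critical point, once its coefficients are renormalized. For $1\le j\le D$ define the \emph{correlation length} $\xi_j$ by
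\[
\xi_j^{-1}=\sup\Big\{\theta\geq0:\int c(z)e^{\theta|z_j|}\,dz<\infty\Big\}.
\]
In the ground state, $\xi_{d+1}^{-1}$ is the energy of the lowest excitation created by $\sum_x\sigma_x^{(3)}$. The symbol $\sim$ means that the ratio tends to $1$.

\begin{theorem}[Infrared asymptotics]\label{oz}
Suppose that $\beta=\infty$ and $d\ge4$, or that $\beta<\infty$ and $d\ge5$. Fix $\delta>0$. There are constants $A,a,b\in(0,\infty)$ such that the following holds.
\begin{enumerate}
\item As $(\lambda,k,l)\to(\lc,0,0)$ with $\lambda<\lc$,
\[
\hat c(k,l)\sim\frac1{A(\lc-\lambda)+a|k|^2+bl^2}.
\]
In particular $\chi^{-1}\sim A(\lc-\lambda)$.
\item As $\lambda\uparrow\lc$ we have $\xi_j\sim\sqrt{a\chi}$ for $j\le d$ and, if $\beta=\infty$, $\xi_{d+1}\sim\sqrt{b\chi}$.
\end{enumerate}
\end{theorem}

When $\beta<\infty$ the frequencies are discrete, so $l=0$ and $b$ plays no role. The theorem gives the critical exponents $\gamma=1$, $\eta=0$ and $\nu=1/2$, together with the existence of the amplitudes. At the quantum critical point it gives dynamical exponent $1$ and emergent Lorentz invariance of the two-point function, with velocity $\sqrt{a/b}$.

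Theorem~1.3 of~\cite{Bj} gives the order of $\chi$ when a critical point is approached along a straight line strictly inside a quadrant. The two sides of the quadrant are left open there. Along the way we remove this restriction for $D>4$.

\begin{theorem}\label{mf}
Let $D>4$ and $\delta_0>0$. There is $C<\infty$ such that
\[
\frac1C\le\big((\delta-\delta_0)+(\lc(\delta_0)-\lambda)\big)\,\chi(\delta,\lambda)\le C
\]
for all $(\delta,\lambda)\neq(\delta_0,\lc(\delta_0))$ near that point with $\delta\ge\delta_0$ and $\lambda\le\lc(\delta_0)$.
\end{theorem}

Theorems~\ref{irb}, \ref{mf} and~\ref{oz} are proved in Sections~\ref{irb_sec}, \ref{mf_sec} and~\ref{oz_sec}, respectively.

\subsection{Discussion}

For the quantum model, the closest work after~\cite{Bj} is that of Kamijima and Sakai~\cite{KS}. They take~\eqref{old} as input and prove $\gamma=1$ for approach by varying the temperature, when $d>4$ and the transverse field is small. We keep the temperature fixed.

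More is known about the classical model. Sakai's lace expansion~\cite{Sak} gives the asymptotics of the critical two-point function in sufficiently high dimension. For all $d>4$, Duminil-Copin and Panis~\cite{DP} proved matching upper and lower bounds up to constants, and they have announced exact asymptotics at the critical point~\cite{talk}. Panis proved that the susceptibility has an amplitude~\cite{Pan24}. His recent work~\cite{Pan26}, which allows a longitudinal field, determines the correlation length up to a logarithmic factor. The proof of Theorem~\ref{oz} also applies when $\delta=0$ and $\beta<\infty$: take $\Gamma=\Lambda$ and $\eps=\beta$, and ignore all temporal edges. It then gives the joint near-critical asymptotics, and the amplitude of the correlation length, for the classical model in every dimension $d\geq5$. These appear to be new as well. In the quantum model there is no symmetry exchanging space and time, and our argument does not need one.

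Theorem~\ref{irb} combines the spectral representation of the transfer matrix, as in~\cite{Sok} and \cite[Section~5]{ADC}, with a sum rule of the double-commutator type used in~\cite{DLS}. The new ingredient in Theorem~\ref{oz} is a Markov chain which deletes clusters of random currents from the lattice. Under this chain the two-point function, viewed as an operator, has drift exactly $-G^2$, and for $D>4$ its fluctuations are small. (The same drift occurs in Eldan's stochastic localization~\cite{Eld}.) Thus $\hat c/(1+s\hat c)$ is nearly the Fourier transform of a positive measure, with controlled tails, and this forces $1/\hat c$ to be nearly quadratic. We then proceed by induction over scales, comparing the model at different values of $\lambda$ through Lebowitz' inequality. Such comparisons are also central in~\cite{DMPS}.

We do not settle the boundary case $D=4$, where logarithmic corrections are expected. Theorem~\ref{irb} holds there, but the proofs of the other two theorems need a bounded bubble-diagram.

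\section{The infrared bound}\label{irb_sec}

Theorem~\ref{irb} follows from a statement about layered Ising models. Let $S$ be a finite set, $M\ge3$, $J>0$ and $W:\{\pm1\}^S\to(0,\infty)$. Give $\sigma\in\{\pm1\}^{S\times\ZZ/M}$ the weight $\prod_nW(\sigma_{\cdot,n})\prod_{u,n}e^{J\sigma_{u,n}\sigma_{u,n+1}}$. For $f:S\to\mathbb C$ with $\sum_u|f(u)|^2=1$ let
\[
g(n)=\sum_{u,v}\overline{f(u)}f(v)\langle\sigma_{u,0}\sigma_{v,n}\rangle,\qquad \hat g(\theta)=\sum_{n=0}^{M-1}g(n)e^{in\theta}.
\]
Regard $W$ as a diagonal matrix and let $\tau_u$ be the matrix which flips the spin at $u$. Put $K=\prod_u(e^J+e^{-J}\tau_u)$, $\tilde T=K^{1/2}WK^{1/2}$, $Z=\tr\,\tilde T^M$ and
\[
\mu=Z^{-1}\sum_u|f(u)|^2\,\tr(\tau_u\tilde T^M).
\]
Since $\tilde T$ is positive definite and has positive entries, $0<\mu\le1$.

\begin{lemma}\label{layer}
The function $g$ is log-convex on $\{0,\dots,M\}$, and
\[
\frac1{\hat g(\theta)}-\frac{\sinh 2J}{\mu}(1-\cos\theta)
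\]
is non-decreasing in $\theta\in[0,\pi]\cap\frac{2\pi}M\ZZ$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{irb}]
Slice $\Gamma$ into layers orthogonal to a coordinate direction, and let $f$ be a normalized plane wave in the other coordinates. Then $\eps\hat g$ is the Fourier transform $\hat G$. In a spatial direction, $\sinh2J\ge2\eps\lambda$ and $\mu\le1$. So $1/\hat G-2\lambda\hat L(k)$ is non-decreasing in each $|k_j|$. In the time direction, $\theta=\eps l$ and $\sinh2J=1/\sinh2\eps\delta$. So
\[
\frac1{\hat G(k,l)}-\frac{1-\cos\eps l}{\eps\mu\sinh2\eps\delta}
\]
is non-decreasing in $|l|\le\pi/\eps$. Here $\tilde T^M/Z$ converges to the Gibbs density matrix as $\eps\to0$, so $\mu\to\langle\sigma_0^{(1)}\rangle_{\Lambda,\beta}$. Move from $(0,0)$ to $(k,l)$ one coordinate at a time, and let $\eps\to0$.
\end{proof}

\subsection{Proof of Lemma~\ref{layer}}

Let $T=W^{1/2}KW^{1/2}$, with eigenvalues $t_i>0$ and a real orthonormal eigenbasis. Let $F$ be multiplication by $\sum_uf(u)\sigma_u$. Then $F_{ij}=F_{ji}$ in this basis, and for $0\le n\le M$,
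\begin{equation}\label{spec}
g(n)=Z^{-1}\tr(F^*T^nFT^{M-n})=Z^{-1}\sum_{i,j}|F_{ij}|^2t_i^nt_j^{M-n}.
\end{equation}
This proves log-convexity. Terms with $t_i=t_j$ contribute to $\hat g(\theta)$ only at $\theta=0$, where they are nonnegative. If $r=t_i/t_j<1$, the terms $(i,j)$ and $(j,i)$ together contribute
\[
Z^{-1}|F_{ij}|^2(t_j^M-t_i^M)\,\frac{(r^{-1}-r)/2}{(1-r)^2/2r+1-\cos\theta}.
\]
Thus $\hat g(\theta)=h(1-\cos\theta)$ for $\theta\ne0$ and $\hat g(0)\ge h(0)$, where $h(E)=\int(\omega+E)^{-1}\nu(d\omega)$ for a positive measure $\nu$ on $(0,\infty)$. Its total mass is $|\nu|=\frac12(g_{-1}-g_1)$, where $g_n$ denotes the right side of~\eqref{spec}.

Let $X=K^{-1/2}FK^{1/2}$. By cyclicity of the trace, and since $g_1$ is unchanged when $F$ and $F^*$ are exchanged,
\[
Zg_{-1}=\tr(X^*X\tilde T^M),\qquad Zg_1=\tr(XX^*\tilde T^M).
\]
Now $X=\sum_uf(u)X_u$, where $X_u=K_u^{-1/2}\sigma_uK_u^{1/2}$ and $K_u=e^J+e^{-J}\tau_u$ act on the site $u$ only. With $\bar K_u=\sigma_uK_u\sigma_u=e^J-e^{-J}\tau_u$ we get
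\[
[X_u^*,X_u]=K_u\bar K_u^{-1}-\bar K_uK_u^{-1}=2\tau_u/\sinh2J.
\]
Hence $|\nu|=\mu/\sinh 2J$. By the Cauchy--Schwarz inequality $h^2\le-|\nu|h'$, that is, $(1/h)'\ge1/|\nu|$. \qed

\subsection{Regularity near the axes}

The next lemma is needed only in Section~\ref{outside}. Its first part is a version of the diagonal monotonicity in \cite[Section~5]{ADC}.

\begin{lemma}\label{axes}
Let $\lambda<\lc$.
\begin{enumerate}
\item If $0\le\eta\le(k_1-k_2)/2\le\pi/2$, then $\hat c(k,0)\le\hat c(k-\eta e_1+\eta e_2,0)+1/4\lambda$.
\item If $\beta=\infty$ and $0<|l|\le1$, then $|\nabla_k\hat c(k,l)|\le C|l|^{-3}$, with $C$ independent of $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $k=(\kappa+\theta,\kappa-\theta,k')$ and $x=(x_1,x_2,x')$, and let
\[
h(n)=\sum_{x:\,x_1-x_2=n}e^{i\kappa(x_1+x_2)+ik'\cdot x'}\int c(x,t)\,dt .
\]
The state is a limit of states in boxes symmetric about the plane $x_1=x_2$. Given the spins on that plane, the two sides are independent mirror images. Apply the resulting reflection positivity to linear functions of the spins and average over translations along the plane and in time. This shows that $(h(i+j))_{i,j\ge0}$ is positive semidefinite. As $h$ is even and summable, $h(n)=\int r^{|n|}\nu(dr)$ for a positive measure $\nu$ on $(-1,1)$, and
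\[
\hat c(k,0)=\int\frac{1-r^2}{1-2r\cos\theta+r^2}\,\nu(dr).
\]
The integrand decreases in $\theta\in[0,\pi/2]$ if $r\ge0$, and is at most its value at $\theta=\pi/2$ if $r<0$. At $\theta=\pi/2$ we have $\hat L(k)\ge2$, so the integral is at most $1/4\lambda$. This proves (1).

For (2), work first in finite volume. Let $\sigma_x(s)=e^{isH}\sigma_x^{(3)}e^{-isH}$ and
\[
\Theta(k,s)=\sum_xe^{ik\cdot x}\,i\langle[\sigma_x(s),\sigma_0(0)]\rangle_{\Lambda,\beta}.
\]
Expanding in a real eigenbasis of $H$ gives finite sums $\Theta=\sum_mw_m\sin\omega_ms$ and, for $l\neq0$, $\hat c_\Lambda=\sum_mw_m\omega_m/(\omega_m^2+l^2)$, with $w_m\omega_m\ge0$. By Theorem~\ref{irb}, $\sum_mw_m\omega_m\le4\delta$. Therefore
\[
\hat c_\Lambda(k,l)=\int_0^\infty e^{-|l|s}\Theta(k,s)\,ds,\qquad|\Theta(k,s)|\le4\delta s .
\]
The Lieb--Robinson bound~\cite{LR} states that $\|[\sigma_x(s),\sigma_0(0)]\|\le Ce^{vs-|x|_1}$, with $C,v$ uniform in $\Lambda$ and $\lambda\le\lc$. So the last display passes to infinite volume along a subsequence, and the limit $\Theta$ is analytic and bounded by $Ce^{vs}$ for $|\mathrm{Im}\,k_j|\le1/2$. By the three-lines theorem, $|\Theta|\le C(1+s)$ for $|\mathrm{Im}\,k_j|\le1/(2+2s)$. Cauchy's estimate gives $|\partial\Theta/\partial k_j|\le C(1+s)^2$ for real $k$, and (2) follows.
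\end{proof}

\section{Mean-field behaviour of the susceptibility}\label{mf_sec}

From now on $D>4$. Constants $C$ may change from line to line. They are uniform for $(\delta,\lambda)$ in compact subsets of $(0,\infty)^2$, and never depend on $N$, $\eps$ or the distance to criticality.

\subsection{The random-current representation}

Points of $\Gamma$ will be denoted by $u,v,w,x,y$. For $U\subseteq\Gamma$ let $G_U(x,y)$ be the two-point function of the subgraph induced by $U$, taken to be $0$ unless $x,y\in U$. By Griffiths' inequalities it is increasing in $U$ and in each $J_e$.

We recall the formalism of~\cite{Aiz}. A current on $U$ assigns an integer $n_e\geq0$ to each edge. Its weight is $w(n)=\prod_eJ_e^{n_e}/n_e!$, and its sources $\partial n$ are the vertices of odd degree. With $Z_U=\sum_{\partial n=\es}w(n)$, let
\[
\bZ_U^{A,B}[F]=Z_U^{-2}\sum_{\partial n_1=A,\ \partial n_2=B}w(n_1)w(n_2)F(n_1+n_2).
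\]
Then $\bZ_U^{A,B}[1]=\langle\sigma_A\rangle_U\langle\sigma_B\rangle_U$. We omit $U$ when $U=\Gamma$, and abbreviate $\{x\}\triangle\{y\}$ to $xy$. Connections $\lra$ use the edges where $n_1+n_2>0$, and $\cC(v)$ is the cluster of $v$. We need two standard tools.
\begin{enumerate}
\item \emph{The switching lemma}:
$\bZ_U^{A,B}[F\one\{x\lra y\}]=\bZ_U^{A\triangle xy,B\triangle xy}[F\one\{x\lra y\}]$.
This remains true if $n_2$ is restricted to $V\subseteq U$, provided $x,y\in V$ and the connection is required to lie in $V$ \cite[Lemma~2.2]{ADS}.
\item \emph{Conditioning on clusters}: given $\cC(v)$, the currents outside it are independent currents on $U\sm\cC(v)$. If one current has exactly two sources $x,y$ outside $\cC(v)$, they can thus be traded for a factor $G_{U\sm\cC(v)}(x,y)$.
\end{enumerate}
For an edge $uw$, switching gives the identity below; the inequality is Lebowitz'~\cite{Leb}:
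\begin{equation}\label{deriv}
\begin{split}
\frac{\partial G_U(x,y)}{\partial J_{uw}}&=\bZ_U^{xy\triangle uw,\es}[u\nlra w]\\
&\le G_U(x,u)G_U(w,y)+G_U(x,w)G_U(u,y).
\end{split}
\end{equation}
Regard $G_U$ as an operator on $L^2(\Gamma,dz)$. Let $\sP$ be the spatial adjacency operator, whose symbol is $\hat\sP(p)=2\sum_{j\le d}\cos k_j$. Then~\eqref{deriv} gives, entrywise,
\begin{equation}\label{leb}
0\le\partial_\lambda G_U\le G_U\sP G_U .
\end{equation}
We also use the following form of the Simon--Lieb inequality~\cite{Sim,Lie}. Sums over $u,w$ always run over neighbours.

\begin{lemma}\label{sl}
If $V\subseteq U$, then $G_U(x,y)-G_V(x,y)$ is at most
\[
\one\{x\in U\sm V\}G_U(x,y)+\sum_{u\in V,\ w\in U\sm V}\tanh(J_{uw})\,G_V(x,u)G_U(w,y).
\]
\end{lemma}

\begin{proof}
We may assume $x\in V$ and $y\in U$. By switching, the difference is the weight, divided by $Z_UZ_V$, of pairs $n_1$ on $U$ and $n_2$ on $V$ with sources $xy$ and $\es$ for which $x$ is not connected to $y$ in $V$. By parity, some edge $uw$ with $n_1$ odd leaves the cluster of $x$ in $V$, and necessarily $w\notin V$. Making $n_1$ even on this edge produces the factor $\tanh J_{uw}$ and the sources $xy\triangle uw$. Keep only the condition that $x\lra u$ in $V$, and switch again.
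\end{proof}

\subsection{The bubble-diagram}

Let $K(r)=\{z:|z_j|\le r\text{ for }j\le D\}$, and put $B=\int c^2\,dz$ and $B(r)=\int_{K(r)^{\mathrm c}}c^2\,dz$.

\begin{lemma}\label{bubble}
For $\lambda<\lc$ and $r\ge1$ we have $B\le C$ and $B(r)\le Cr^{-1/2}$.
\end{lemma}

\begin{proof}
The first bound follows from $\hat c\le C|p|^{-2}$ and Plancherel's formula. Fix $j\le D$ and $0<h\le2$, and let $p_\perp$ denote the coordinates other than $p_j$. The integral
\[
\int\big(\hat c(p+he_j)-\hat c(p)\big)^2\,dp_j
\]
is at most $C|p_\perp|^{-3}$ by the infrared bound. By monotonicity in $|p_j|$ it is also at most $2h\sup_{p_j}\hat c^2\le Ch|p_\perp|^{-4}$. The geometric mean of these bounds is $Ch^{1/2}|p_\perp|^{-7/2}$, which is integrable because $D-1\ge4$. Hence $\int c^2(1-\cos hz_j)\,dz\le Ch^{1/2}$. Average over $h\in[0,2/r]$; the average of $1-\cos hz_j$ is at least $1/2$ when $|z_j|\geq r$.
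\end{proof}

\subsection{Differential inequalities}

\begin{lemma}\label{diff}
There are $C$ and $\chi_0$ such that, in the region where $\lambda<\lc(\delta)$ and $\chi\ge\chi_0$,
\[
\frac1C\le-\frac{\partial\chi^{-1}}{\partial\lambda}\le2d,\qquad\frac1C\le\frac{\partial\chi^{-1}}{\partial\delta}\le C,
\]
in the sense of difference quotients. The bound $2d$ holds for all $\lambda<\lc(\delta)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{mf}]
Apply Lemma~\ref{diff} along the path from $(\delta_0,\lambda')$ to $(\delta,\lambda')$ and then to $(\delta,\min\{\lambda,\lambda'\})$. Let $\lambda'\uparrow\lc(\delta_0)$, so that $\chi^{-1}\to0$ at the starting point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{diff}]
The bound $2d$ follows from~\eqref{leb}. We next prove an inequality of Aizenman--Graham type~\cite{AG}; compare \cite[Lemma~3.1]{Bj}. Lemma~\ref{sl} with $V=\Gamma\sm\cC(v)$ gives
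\begin{multline*}
G(x,v)\le\one\{x\in\cC(v)\}G(x,v)\\
+\sum_{u,w}\one\{w\in\cC(v)\}\tanh(J_{uw})G_{\Gamma\sm\cC(v)}(x,u)G(w,v).
\end{multline*}
Apply $\bZ^{vy,\es}$. The left side becomes $G(x,v)G(v,y)$ and the first term becomes $G(x,v)^2G(x,y)$. In the sum we use conditioning, switching, and conditioning on $\cC(u)$:
\begin{align*}
\bZ^{vy,\es}[\one\{w\in\cC(v)\}G_{\Gamma\sm\cC(v)}(x,u)]
&=\bZ^{vy,xu}[w\lra v,\,u\nlra v]\\
&=\bZ^{wy,xu\triangle wv}[w\lra v,\,u\nlra w]\\
&\le G(w,v)\,\bZ^{wy,xu}[u\nlra w].
\end{align*}
The last factor equals $\bZ^{xy\triangle uw,\es}[x\lra u,\,u\nlra w]$. By~\eqref{deriv}, its sum over the two orientations of $uw$ is at most $\partial G(x,y)/\partial J_{uw}$. Integrate over $v$ and $y$, and let $\eps\to0$. On temporal edges $dJ/d\delta\to-1/2\delta$, so with $B_\Lambda=\int c_\Lambda^2\,dz$ we obtain
\begin{equation}\label{ag}
\chi_\Lambda^2\le B_\Lambda\big(\chi_\Lambda+\lambda\,\partial_\lambda\chi_\Lambda-2\delta\,\partial_\delta\chi_\Lambda\big).
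\end{equation}
Both $\chi_\Lambda$ and $B_\Lambda$ are monotone along the paths used here. We may therefore assume on these paths that $\chi_\Lambda$ is large and $B_\Lambda\le C$, integrate in finite volume, and let $N\to\infty$.

Suppose $\beta=\infty$ and write $m=1/\chi$. Integrating~\eqref{ag} gives
\[
m(\delta,\lambda)-m(\delta e^{-2t},\lambda e^t)\ge t/C
\]
for small $t>0$. Rescaling time shows that $m(\delta,\lambda)=\delta\,m(1,\lambda/\delta)$. Hence $m(\delta,\lambda)-m(\delta,\lambda e^{3t})\ge t/C-2t\,m(\delta,\lambda)$. For $\chi_0$ large this is the lower bound in $\lambda$. The bounds in $\delta$ follow from the same scaling relation.

Suppose $\beta<\infty$. Fix a site of $\Lambda$ and let $X$ be the time circle above it. Change the coupling on its $2d$ bonds from $\lambda$ to $\theta$, and its transverse field from $\delta$ to $\kappa$. Let $\Psi(\theta,\kappa)=\iint G(x,y)\,dx\,dy$ in the modified model, and put
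\[
F_1(\theta)=\partial_\theta\Psi(\theta,\delta),\qquad F_2(\kappa)=-\partial_\kappa\Psi(\lambda,\kappa).
\]
In the limit $\eps\to0$ we have $F_1(\lambda)=2\beta\partial_\lambda\chi_\Lambda$ and $F_2(\delta)=-\beta\partial_\delta\chi_\Lambda$. We claim that for $i=1,2$, uniformly for $0<s\le t$ with $t^2/s$ bounded,
\begin{equation}\label{series}
F_i(s)\le CF_i(t),\qquad F_i(t)^2\le CF_i(s)F_i(t^2/s),
\end{equation}
where the first inequality needs only that $t$ is bounded.

By~\eqref{deriv}, $Z_\Gamma^2F_1$ is a power series in $\theta$ with nonnegative coefficients. For $F_2$, sum over the two currents on each temporal edge of $X$, keeping track only of their parities and of whether both vanish. The resulting weights are $\sinh^2J$, $\sinh J\cosh J$ and $1$. After division by $\sinh^2J$ they become $1$, $e^{2\eps\kappa}$ and $e^{4\eps\kappa}-1$. The differentiated edge carries no current, and contributes $(e^{4\eps\kappa}-1)|dJ/d\kappa|=2\eps e^{2\eps\kappa}$. So $\tilde Z^2F_2$ is a power series in $\kappa$ with nonnegative coefficients, where $\tilde Z=Z_\Gamma/\sinh^MJ$. Such series satisfy~\eqref{series} with $C=1$. Since $|\partial_\theta\log Z_\Gamma|\le2d\beta$ and $|\partial_\kappa\log\tilde Z|\le2\beta$, the claim follows.

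Let $Y(\kappa)=\Psi(\lambda,\kappa)-\iint G_{\Gamma\sm X}\ge0$. By~\eqref{series}, for bounded $\kappa$,
\[
F_2(\kappa)\le C\big(Y(\kappa)-Y(\kappa+1)\big)\le CY(\kappa).
\]
Also $Y(\delta)\le\beta^2+\int_0^\lambda F_1\le\beta^2+CF_1(\lambda)$. Thus $-\partial_\delta\chi_\Lambda\le C(1+\partial_\lambda\chi_\Lambda)$. This gives the upper bound in $\delta$ and, with~\eqref{ag}, the lower bound $F_1(\lambda)\ge\chi_\Lambda^2/C$.

It remains to bound $F_2(\delta)$ from below. When $\theta=2\lambda$, Lemma~\ref{sl} with $V=\Gamma\sm X$ shows that $\int G(x,y)\,dx\le C\chi_\Lambda$ for every $y$. Then~\eqref{deriv} gives $F_1(2\lambda)\le C\chi_\Lambda^2$. By~\eqref{series}, $F_1\ge\chi_\Lambda^2/C$ on $[\lambda/2,\lambda]$, so $Y(\delta)\ge\chi_\Lambda^2/C$. On the other hand, an isolated circle has susceptibility $\tanh(\beta\kappa)/\kappa$. Lemma~\ref{sl}, used with $V=\Gamma\sm X$ and then with $V=X$, therefore gives
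\[
Y(\kappa)\le\beta(1+2d\lambda\chi_\Lambda)^2/\kappa\qquad(\kappa\ge\delta).
\]
Choose a constant $R>\delta$ with $Y(R)\le Y(\delta)/2$. Then $F_2(R)\ge\chi_\Lambda^2/C$, while $F_2(R^2/\delta)\le CY(\delta)\le C\chi_\Lambda^2$. By~\eqref{series}, $F_2(\delta)\ge\chi_\Lambda^2/C$.
\end{proof}

\section{Infrared asymptotics}\label{oz_sec}

Throughout this section $\delta$ is fixed, $\lambda'\le\lambda<\lc$ are close to $\lc$, and $\chi'=\chi(\lambda')$. Momenta $p$ lie in $\RR^D$, so that $l=0$ when $\beta<\infty$. From Lemma~\ref{diff} and~\eqref{leb} we have
\begin{equation}\label{comp}
\lambda-\lambda'\le C_1\Big(\frac1{\chi'}-\frac1\chi\Big),\qquad 0\le c_\lambda-c_{\lambda'}\le\int_{\lambda'}^\lambda c_\mu*\sP c_\mu\,d\mu .
\end{equation}
Define the normalized exponential moments
\[
\cM_j(\lambda,\theta)=\frac1\chi\int c_\lambda(z)e^{\theta|z_j|}\,dz .
\]
The main step towards Theorem~\ref{oz} is the following.

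\begin{proposition}\label{window}
There are $a,b,\alpha>0$ such that, with $Q(p)=a|k|^2+bl^2$,
\[
\big|\hat c(p)^{-1}-\chi^{-1}-Q(p)\big|\le C\chi^{-1-\alpha}\qquad\text{for }|p|\le\chi^{\alpha-1/2}.
\]
Moreover $\cM_j(\lambda,1/(C\sqrt\chi))\le4$ for $j\le D$.
\end{proposition}

It is proved in Sections~\ref{dil_sec}--\ref{ind_sec}. Theorem~\ref{oz} is deduced in Sections~\ref{amp_sec} and~\ref{outside}.

\subsection{Random dilution}\label{dil_sec}

Let $\alpha_0=1/(2D+2)$.

\begin{lemma}\label{dilution}
Let $s>0$, $\phi=\hat c_\lambda/(1+s\hat c_\lambda)$ and $\mathcal E=(s\chi^{3-\alpha_0})^{1/2}$. There are finite positive measures $\pi_1,\pi_2$ on space-time such that
\begin{equation}\label{dom}
\pi_1\le c_{\lambda'}\,dz+(\lambda-\lambda')\pi_2
\end{equation}
and, for all $p$,
\[
|\hat\pi_1(p)-\phi(p)|\le C\mathcal E,\qquad|\hat\pi_2(p)-\hat\sP(p)\phi(p)^2|\le C\chi\mathcal E .
\]
\end{lemma}

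\begin{proof}
We work on $\Gamma$ with coupling $\lambda$. Until the last paragraph, $\chi$, $B$, $B(r)$ and $\phi$ refer to $G$. Let $(U_s)_{s\ge0}$ be the following Markov chain on subsets of $\Gamma$, started from $\Gamma$. In state $U$, each $v\in U$ causes at rate $\eps$ a jump to $U\sm\cC$, where $\cC=\cC(v)$ is sampled afresh from the probability measure $\bZ_U^{\es,\es}$. Put $\Delta_v=G_U-G_{U\sm\cC}$, which has nonnegative entries. By conditioning and switching,
\begin{equation}\label{drift}
E\Delta_v(x,y)=\bZ_U^{xy,\es}[x\lra v]=G_U(x,v)G_U(v,y).
\end{equation}
So the operator $G_{U_s}$ has drift $-G_{U_s}^2$.

We first show that the jumps are small. Fix $U$ and $x$, and let $\bar\Delta_v=\int\Delta_v(x,y)\,dy\le\chi$. Let $K_v=v+K(r)$. Remove from $U$ first $K_v$ and then the rest of $\cC$. Two applications of Lemma~\ref{sl} give $\bar\Delta_v\le\chi(N_v+Y_v)$, where
\begin{align*}
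N_v&=\one\{x\in K_v\}+\sum_{u\notin K_v,\ w\in K_v}\tanh(J_{uw})G(x,u),\\
Y_v&=\one\{x\in\cC\sm K_v\}+\sum_{u\in U\sm\cC,\ w\in\cC\sm K_v}\tanh(J_{uw})G(x,u).
\end{align*}
Here $N_v$ is not random, and $E\bar\Delta_v\le\chi G(x,v)$ by~\eqref{drift}. Thus
\[
E\bar\Delta_v^2\le\chi^2N_vG(x,v)+\chi^2EY_v .
\]
The sum of $\tanh J_e$ over the boundary edges of $K(r)$ is at most $Cr^D$. By the Cauchy--Schwarz inequality, $\int N_vG(x,v)\,dv\le Cr^D(1+B)$.

Next, $P(w\in\cC)=G_U(v,w)^2$ by switching. If $w\in\cC$ and $u\in U\sm\cC$, then both currents vanish on $uw$. Replacing them by arbitrary even values preserves the sources and the event $w\in\cC$, and multiplies the total weight by $\cosh^2J_{uw}$. Hence
\[
P(w\in\cC,\ u\in U\sm\cC)\le G(v,w)^2/\cosh^2J_{uw}.
\]
With~\eqref{small} this gives $\int EY_v\,dv\le(1+C\chi)B(r)$. Altogether, for all $U$ and $x$,
\begin{equation}\label{var}
\int_U E\bar\Delta_v^2\,dv\le\mathcal V:=C\chi^2r^D(1+B)+C\chi^3B(r).
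\end{equation}

Now let $e_p(z)=e^{ip\cdot z}$ with $p$ in the dual torus. Put $\phi_s=\hat G(p)/(1+s\hat G(p))$, $f_s=G_{U_s}e_p$ and $g_s=f_s-\phi_se_p$. Then $g_0=0$. Since $d\phi_s/ds=-\phi_s^2$, the drift of $g_s$ is
\[
-G_{U_s}f_s+\phi_s^2e_p=-(G_{U_s}+\phi_s)g_s .
\]
The operator $G_{U_s}$ is a covariance, hence positive semidefinite, and $\phi_s\ge0$. So the drift can only decrease the $L^2$-norm of $g_s$. The jump of $g_s(x)$ caused by $v$ is at most $\bar\Delta_v$ in absolute value. By~\eqref{var}, with $|\Gamma|=\int_\Gamma dz$,
\begin{equation}\label{conc}
\frac d{ds}E\|g_s\|^2\le|\Gamma|\mathcal V,\qquad\text{so}\qquad E\|g_s\|^2\le|\Gamma|\,s\mathcal V .
\end{equation}
Let $\pi_1$ and $\pi_2$ have densities $EG_{U_s}(0,z)$ and $E(G_{U_s}\sP G_{U_s})(0,z)$. By translation invariance,
\[
\hat\pi_1(p)=|\Gamma|^{-1}E\langle e_p,f_s\rangle,\qquad\hat\pi_2(p)=|\Gamma|^{-1}E\langle f_s,\sP f_s\rangle .
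\]
Since $|f_s|\le\chi$ and $\phi_s\le\chi$, \eqref{conc} gives the two estimates with $\sqrt{s\mathcal V}$ in place of $\mathcal E$. For~\eqref{dom}, integrate~\eqref{leb} from $\lambda'$ to $\lambda$ with $U=U_s$ fixed. Use that $G_U\sP G_U$ is largest at $\lambda$, and that $G_U\le G$ at $\lambda'$.

Finally let $\eps\to0$ and $N\to\infty$. The two densities are dominated by $G$ and $G\sP G$, which converge in $L^1$. So the measures converge weakly along a subsequence, and the inequalities persist. Taking $r=\chi^{1/(D+1)}$, Lemma~\ref{bubble} gives $\mathcal V\le C\chi^{3-\alpha_0}$ in the limit.
\end{proof}

\subsection{The estimate at one scale}

\begin{lemma}\label{persist}
For each $K\ge1$ there is $\rho_K>1$ with the following property. If $\chi\le\rho_K\chi'$, $\theta\le1$ and $\cM_j(\lambda',\theta)\le K$, then $\cM_j(\lambda,\theta)\le2K$.
\end{lemma}

\begin{proof}
Let $y(\mu)=\int c_\mu(z)\exp(\theta\min\{|z_j|,n\})\,dz$. The weight is bounded and submultiplicative, so~\eqref{comp} gives $y(\mu)\le y(\lambda')+2de\int_{\lambda'}^\mu y^2$. By comparison with the corresponding differential equation,
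\[
\frac1{y(\lambda)}\ge\frac1{K\chi'}-\frac{2deC_1(1-1/\rho_K)}{\chi'}\ge\frac1{2K\chi'}
\]
if $\rho_K$ is close enough to $1$. Let $n\to\infty$.
\end{proof}

Let $\rho=\min\{\rho_2,2\}$. For $n\ge n_0$, with $n_0$ large, define $\lambda_n$ by $\chi(\lambda_n)=\rho^n$. Put
\[
R_j(n)=\inf\{R:\cM_j(\lambda_n,1/R)\le2\},\qquad q_j(\lambda)=\frac1{2\chi^2}\int z_j^2\,c_\lambda(z)\,dz .
\]
The $R_j(n)$ are finite by exponential decay, and $\cM_j(\lambda_n,1/R_j(n))\le2$. Expanding Theorem~\ref{irb} at $p=0$ gives $q_j\ge1/C$. Hence $R_j(n)^2\ge\rho^nq_j(\lambda_n)\ge\rho^n/C$.

Call $n$ a \emph{record} in direction $j$ if
\[
R_j(n-i)\le\rho^{-i/3}R_j(n)\qquad\text{for all }0\le i\le n-n_0 .
\]
Since $\rho^{-n/3}R_j(n)\to\infty$, each direction has infinitely many records. Below, $\cJ$ is either $\{1,\dots,d\}$ or $\{1,\dots,D\}$, and momenta are supported on the coordinates in $\cJ$.

\begin{lemma}\label{onescale}
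There is $\alpha_1>0$ such that the following holds. Let $n$ be a large record in all directions $j\in\cJ$, and let $\|p\|=\max_{j\in\cJ}R_j(n)|p_j|$. For $\lambda\in[\lambda_n,\lambda_{n+1}]$ and $\|p\|\le\chi^{\alpha_1}$,
\[
\Big|\frac\chi{\hat c(p)}-1-\chi\sum_{j\in\cJ}q_j(\lambda)p_j^2\Big|\le C\chi^{-\alpha_1}.
\]
\end{lemma}

\begin{proof}
Let $\Omega=\chi/\hat c-1\ge0$. By Lemma~\ref{persist}, $\cM_j(\lambda,1/R_j(n))\le4$. Taylor expansion and reflection symmetry then give a constant $C_2$ such that, for $\|p\|\le1/C_2$,
\begin{equation}\label{taylor}
\Omega(p)\le C\|p\|^2,\qquad\Big|\Omega(p)-\chi\sum_jq_jp_j^2\Big|\le C\|p\|^4 .
\end{equation}
Let $u=\chi^{\alpha_0/9}$, and let $i$ be the largest integer with $8dC_1\rho^{i+1}\le u$. We apply Lemma~\ref{dilution} with $s=(u-1)/\chi$ and $\lambda'=\lambda_{n-i}$. Then
\[
\phi=\frac{\chi}{u+\Omega},\qquad\mathcal E\le\chi u^{-4},\qquad2d\chi(\lambda-\lambda')\le\frac u4 .
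\]
Since $n$ is a record, $\cM_j(\lambda',\rho^{i/3}/R_j(n))\le2$. Also $\chi'\le\rho^{-i}\chi$ and $\rho^i\ge u/C$. Therefore
\begin{equation}\label{tail}
\frac1\chi\int(1-\cos p\cdot z)^2c_{\lambda'}(z)\,dz\le C\|p\|^4u^{-7/3}.
\end{equation}

Write $P=1+\|p\|$. We need an a priori bound on $\Omega$. Put $\omega=u\Omega/(u+\Omega)$, so that $\hat\pi_1/\chi=u^{-1}-\omega u^{-2}+O(u^{-4})$. Integrating $1-\cos2t\le4(1-\cos t)$, with $t=p\cdot z$, against $\pi_1$ gives $\omega(2p)\le4\omega(p)+Cu^{-2}$. Iterating from the range of~\eqref{taylor} yields $\omega\le CP^2$. Hence $\Omega\le CP^2$ for $P\le2u^{1/100}$.

In this range $\hat\sP(p)=2d+O(P^2/\chi)$, because $R_j(n)^2\ge\chi/C$. So
\[
\frac{\hat\pi_1}\chi=\frac1u-\frac\Omega{u^2}+O\Big(\frac{P^4}{u^3}\Big),\qquad
\frac{\hat\pi_2}{2d\chi^2}=\frac1{u^2}-\frac{2\Omega}{u^3}+O\Big(\frac{P^4}{u^4}\Big).
\]
Let $P\le u^{1/100}$ and $W=2\Omega(p)-\frac12\Omega(2p)$. Integrate the nonnegative function
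\[
(1-\cos p\cdot z)^2=\tfrac32-2\cos p\cdot z+\tfrac12\cos2p\cdot z
\]
against~\eqref{dom}, and divide by $\chi$. Using~\eqref{tail} we obtain
\[
0\le\frac W{u^2}+O\Big(\frac{P^4}{u^3}\Big)\le CP^4u^{-7/3}+\frac u4\Big(\frac{2W}{u^3}+O\Big(\frac{P^4}{u^4}\Big)\Big).
\]
The coefficient of $W$ on the right is half of that in the middle. It follows that
\[
|4\Omega(p)-\Omega(2p)|=2|W|\le CP^4u^{-1/3}.
\]
Iterating, $|\Omega(p)-4^h\Omega(2^{-h}p)|\le C4^hP^4u^{-1/3}$ for integers $h\geq0$. Choose $4^h$ of order $u^{1/6}$, so that~\eqref{taylor} applies to $2^{-h}p$. This gives
\[
\Big|\Omega(p)-\chi\sum_jq_jp_j^2\Big|\le CP^4u^{-1/6}\le Cu^{-1/8}.
\]
We may take $\alpha_1=\alpha_0/1000$.
\end{proof}

\subsection{Proof of Proposition~\ref{window}}\label{ind_sec}

We will repeatedly use the test function $w(y)=\prod_{j\in\cJ}(1-|y_j|)_+^2$ on $\RR^{\cJ}$. Its Fourier transform
\begin{equation}\label{test}
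\check w(z)=\prod_{j\in\cJ}\frac{4(z_j-\sin z_j)}{z_j^3}\ge\frac1C\prod_{j\in\cJ}\frac1{1+z_j^2}
\end{equation}
is positive. Thus pointwise inequalities in space-time survive when their Fourier transforms are integrated against dilates of $w$. Note that $|\cJ|\ge4$, so $\int w|y|^{-3}dy<\infty$. Recall also that a variable $X$ with characteristic function $1/(1+\zeta^2t^2)$ satisfies $Ee^{\theta|X|}=1/(1-\theta\zeta)$ if $\theta\zeta<1$, and $Ee^{\theta|X|}=\infty$ otherwise. We call its law the Laplace law with parameter $\zeta$.

We run the following three steps first with $\cJ=\{1,\dots,d\}$ and then, if $\beta=\infty$, with $\cJ=\{1,\dots,d+1\}$. Let $n$ be a large record in all directions of $\cJ$, and write $R_j=R_j(n)$. Such $n$ exist in the first run because the spatial directions are equivalent. They exist in the second because the first run shows that every large $n$ is a spatial record.

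\emph{Step 1: $\rho^nq_j(\lambda_n)/R_j^2\to1/4$ as $n\to\infty$ along records.}
We have $1/R_j(n-1)\ge\rho^{1/3}/R_j$, so Lemma~\ref{persist} gives $\cM_j(\lambda_n,\rho^{1/3}/R_j)\le4$. By continuity, $\cM_j(\lambda_n,1/R_j)=2$. Consider the law of $z_j/R_j$ under $c_{\lambda_n}dz/\rho^n$. By Lemma~\ref{onescale}, every subsequential limit is a Laplace law, and its parameter $\zeta\geq0$ satisfies $\zeta^2=\lim\rho^nq_j(\lambda_n)/R_j^2$. By uniform integrability $1/(1-\zeta)=2$, so $\zeta=1/2$.

\emph{Step 2: $q_j(\lambda)=q_j(\lambda_n)(1+O(\rho^{-n\alpha_1}))$ for $\lambda\in[\lambda_n,\lambda_{n+1}]$.}
Let $\zeta_j(\lambda)=\rho^nq_j(\lambda)/R_j^2$. These numbers are bounded above because $\cM_j(\lambda,1/R_j)\le4$. They are bounded away from $0$ by Step~1 and $c_\lambda\ge c_{\lambda_n}$. Put $T=\rho^{n\alpha_1}$ and $p_j=Ty_j/R_j$. By Lemma~\ref{onescale}, on the support of $w$,
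\[
h_\lambda(y):=T^2\rho^{-n}\hat c_\lambda(p)=\frac1{\sum_j\zeta_j(\lambda)y_j^2+\tau_\lambda(y)},\qquad\frac1{CT^2}\le\tau_\lambda(y)\le\frac C{T^2}.
\]
Hence $\int wh_\lambda=I(\zeta(\lambda))+O(1/T)$, where $I(\zeta)=\int w(y)(\sum_j\zeta_jy_j^2)^{-1}dy$. By~\eqref{comp}, $0\le c_\lambda-c_{\lambda_n}\le C\rho^{-n}c_\lambda*\sP c_\lambda$. So by~\eqref{test},
\[
0\le\int w(h_\lambda-h_{\lambda_n})\le\frac C{T^2}\int wh_\lambda^2\le\frac CT .
\]
Thus $|I(\zeta(\lambda))-I(\zeta(\lambda_n))|\le C/T$. In the first run all the $\zeta_j$ are equal and $I$ is a constant multiple of their inverse, which proves the claim. In the second run the claim is already known for $j\le d$. It follows for $j=d+1$ because $I$ is smooth and $\partial I/\partial\zeta_{d+1}\le-1/C$ on the relevant compact set.

\emph{Step 3: $n+1$ is a record in all directions of $\cJ$.}
By Steps~1 and~2 and Lemma~\ref{onescale}, the law of $z_j/R_j$ at $\lambda_{n+1}$ converges along records to the Laplace law with parameter $\sqrt\rho/2$. By Fatou's lemma,
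\[
\liminf\cM_j(\lambda_{n+1},\rho^{-1/3}/R_j)\ge\frac1{1-\rho^{1/6}/2}>2 .
\]
So $R_j(n+1)\ge\rho^{1/3}R_j(n)$ for every large record $n$, as required.

By induction, all large $n$ are records. The errors in Step~2 are summable. Hence $q_j(\lambda)$ converges as $\lambda\uparrow\lc$ to a limit in $(0,\infty)$, with error $O(\chi^{-\alpha_1})$. Call the limit $a$ for $j\le d$ and $b$ for $j=d+1$. By Step~1, $R_j(n)$ is of order $\rho^{n/2}$. The proposition now follows from Lemmas~\ref{persist} and~\ref{onescale}, with $\alpha=\alpha_1/3$. \qed

\subsection{Critical amplitudes}\label{amp_sec}

\begin{proof}[Proof of Theorem~\ref{oz}(2)]
Let $q$ be $a$ or $b$ according to the direction $j$, and put $L=\sqrt{q\chi}$. By Proposition~\ref{window}, the law of $z_j/L$ under $c\,dz/\chi$ converges to the Laplace law with parameter $1$.

Let $g$ be the marginal of $c$ in direction $j$. By Lemma~\ref{layer} it is log-convex on the positive half-line, so $g(t+s)\le e^{-s/\xi_j}g(t)$ for $s,t\ge0$. The event $|z_j|\ge s$ therefore has probability at most $2e^{-s/\xi_j}$ for integers $s\geq0$. For $s=\lfloor xL\rfloor$ this probability tends to $e^{-x}$. Letting $x\to\infty$ gives $\limsup L/\xi_j\le1$.

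Conversely, let $\vartheta_*$ be the supremum of those $\vartheta$ for which $\cM_j(\lambda,\vartheta/L)$ stays bounded as $\lambda\uparrow\lc$. Then $\vartheta_*>0$ by Proposition~\ref{window}. Suppose $\vartheta_*<1$ and let $K=1/(1-\vartheta_*)$. For $\vartheta<\vartheta_*$, uniform integrability gives $\cM_j(\lambda,\vartheta/L)\to1/(1-\vartheta)<K$. Apply Lemma~\ref{persist} with $\chi=\rho_K\chi'$. It shows that $\cM_j(\lambda,\vartheta\sqrt{\rho_K}/L)$ stays bounded, which is a contradiction for $\vartheta$ near $\vartheta_*$. So $\vartheta_*\ge1$ and $\liminf L/\xi_j\ge1$.
\end{proof}

\begin{lemma}\label{amplitude}
There is $A\in(0,\infty)$ such that $\chi^{-1}\sim A(\lc-\lambda)$.
\end{lemma}

\begin{proof}
Let $u_4$ be the fourth Ursell function of the Ising model on $\Gamma$. By its definition,
\[
\partial_\lambda G(x,y)=(G\sP G)(x,y)+\eps\sum_{uw\text{ spatial}}u_4(x,y,u,w).
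\]
Camia, Jiang and Newman \cite[Theorem~1]{CJN} proved that $u_4$ is non-increasing in every coupling, for any ferromagnetic pair interaction on a finite graph and any four vertices. With~\eqref{leb} this gives
\begin{equation}\label{concave}
\partial_\lambda^2G\le2\,G\sP G\sP G .
\end{equation}

Now let $\rho>1$ be arbitrary; in this proof constants may depend on it. Let $m_n=\rho^{-n}=1/\chi(\lambda_n)$ and
\[
A_n=\frac{m_{n-1}-m_n}{\lambda_n-\lambda_{n-1}}\in[1/C_1,2d].
\]
Fix a large $n$, put $\tau=m_n^\alpha$ and $L^2=\tau/m_n$, and take $\cJ=\{1,\dots,D\}$. Let $F(\lambda)=\int w(y)\hat c_\lambda(y/L)\,dy$. For $|i-n|\le1$, Proposition~\ref{window} gives on the support of $w$
\[
\hat c_{\lambda_i}(y/L)=\frac{L^2}{Q(y)+L^2m_i(1+O(\tau))}.
\]
Since $D\ge5$ we have $\int w|y|^{-9/2}dy<\infty$. Hence, for $i=n$ and $i=n+1$,
\[
\frac{F(\lambda_i)-F(\lambda_{i-1})}{\lambda_i-\lambda_{i-1}}=L^4A_i\Big(\int\frac w{Q^2}\,dy+O(\tau^{1/4})\Big).
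\]
By~\eqref{concave} and~\eqref{test}, the quotient for $i=n+1$ exceeds that for $i=n$ by at most
\[
Cm_n\int w(y)\hat c_{\lambda_{n+1}}(y/L)^3\,dy\le CL^4\tau\int\frac{w(y)\,dy}{(|y|^2+\tau)^3}\le CL^4\tau^{1/4}.
\]
Thus $A_{n+1}\le A_n+C\rho^{-n\alpha/4}$. So $A_n$ converges, and $m_n/(\lc-\lambda_n)$ has the same limit. By monotonicity of $\chi$, the upper and lower limits of $\chi^{-1}/(\lc-\lambda)$ differ by a factor at most $\rho^2$. Let $\rho\downarrow1$.
\end{proof}

\subsection{Larger momenta}\label{outside}

\begin{proof}[Proof of Theorem~\ref{oz}(1)]
By Lemma~\ref{amplitude}, it suffices to show that $\hat c_\lambda(p)(\chi^{-1}+Q(p))\to1$ along a subsequence of any sequence $(\lambda,p)\to(\lc,0)$. If $\chi|p|^2$ is bounded along a subsequence, this is Proposition~\ref{window}. So let $L=1/|p|$ and assume that $\chi/L^2\to\infty$ and $Lp\to y^*$. By symmetry we may take all coordinates of $p$ to be nonnegative. Put $h(y)=L^{-2}\hat c_\lambda(y/L)$. We must show that $h(Lp)\to1/Q(y^*)$.

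We first claim that, for either choice of $\cJ$,
\begin{equation}\label{generic}
h\to1/Q\quad\text{locally uniformly on }(0,\infty)^{\cJ}.
\end{equation}
Fix $K$ and choose $\lambda'$ with $\chi'=KL^2$; eventually $\lambda'\le\lambda$. Let $h_K(y)=L^{-2}\hat c_{\lambda'}(y/L)$. By Proposition~\ref{window}, $h_K\to1/(K^{-1}+Q)$ locally uniformly. Let $\varphi$ be smooth with compact support in $\RR^{\cJ}$. By~\eqref{test}, $|\check\varphi|\le C_\varphi\check w$. As $c_\lambda-c_{\lambda'}\ge0$, it follows that
\[
\Big|\int\varphi\,(h-h_K)\Big|\le C_\varphi\int w\,(h-h_K).
\]
Theorem~\ref{irb} and~\eqref{comp} give $\hat c_\mu(p)\le C/(\lc-\mu+|p|^2)$ and $\lc-\lambda'\le C_1/KL^2$. Using~\eqref{comp} once more, with $\tau=L^2(\lc-\mu)$,
\[
\int w\,(h-h_K)\le C\int_0^{C_1/K}d\tau\int\frac{w(y)\,dy}{(\tau+|y|^2)^2}\le CK^{-1/2}.
\]
Letting $K\to\infty$ shows that $h\to1/Q$ as distributions on $\RR^{\cJ}$. Each $h$ is monotone in every coordinate, and $1/Q$ is continuous away from $0$. So~\eqref{generic} follows.

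Let $\eta>0$ be small. By monotonicity $h(Lp)\ge h(Lp+\eta(1,\dots,1))$. Applying~\eqref{generic} and letting $\eta\to0$ gives $\liminf h(Lp)\ge1/Q(y^*)$.

For the upper bound, suppose first that $\beta=\infty$ and $y^*_{d+1}>0$. By Lemma~\ref{axes}(2), adding $\eta$ to each spatial coordinate of $Lp$ changes $h$ by $O(\eta)$. At the new point~\eqref{generic} applies with $\cJ=\{1,\dots,d+1\}$.

Otherwise we may set $l=0$, which can only increase $h$, and assume that $y_1^*>0$. For each $j\le d$ with $y_j^*=0$, subtract $\eta$ from the first coordinate of $Lp$ and add it to the $j$th. By Lemma~\ref{axes}(1), this decreases $h$ by at most $O(L^{-2})$. At the new point~\eqref{generic} applies with $\cJ=\{1,\dots,d\}$. In both cases, letting $\eta\to0$ gives $\limsup h(Lp)\le1/Q(y^*)$.
\end{proof}

\end{document}
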